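\documentclass[12pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\kk}{\mathsf k}
\newcommand{\pp}{\mathsf p}
\newcommand{\VV}{\mathsf V}
\newcommand{\ff}{\mathbf f}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\rI}{\mathrm{I}}
\newcommand{\rII}{\mathrm{II}}
\newcommand{\Aqp}{\mathcal A_{q,p}(\widehat{gl}(N)_c)}

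\title{\bf Free field realization of elliptic quantum algebras\\ of vertex type at level one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bosonize the level one module of the elliptic quantum algebra $\Aqp$, together with its vertex operators of both types, for every $N$ and generic numerical values of $p$ and $q$. The operators are explicit lattice path sums in one free boson, and they are characterized through the Macdonald operator. This answers a question raised by Foda et al.\ in 1994. For $N=2$ we prove the conjecture of Jimbo and Shiraishi that the fusion of two eight-vertex vertex operators obeys the twisted deformed Virasoro algebra, central terms included.
\end{abstract}

\section{Introduction}

The elliptic quantum algebra $\Aqp$ was designed to describe the space of states of Baxter's eight-vertex model ($N=2$) and of Belavin's $\ZZ_N$ generalization. It is defined by one relation $RLL=LLR^*$ involving two elliptic nomes. Foda, Iohara, Jimbo, Kedem, Miwa and Yan \cite{FIJKMY} conjectured that at level $c=1$ it has highest weight modules carrying vertex operators of two types. They ended their paper by asking whether these modules can be bosonized.

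Existence was obtained by a quasi-Hopf twist of the quantum affine algebra \cite{Fron,JKOS}, with the nome $p$ treated as a formal variable. Lashkevich and Pugai \cite{LP} found free field formulas for eight-vertex correlation functions, but their operators act on the space of states of a face model. Shiraishi \cite{Shi} stressed the need for a direct construction at finite $p$, and proposed one for $N=2$ at the three values $p=q^3,q^4,q^6$. We know of no such construction for generic $p$, for any $N$.

A second question is how the deformed Virasoro algebra (DVA) of \cite{SKAO} arises from the elliptic algebra. Avan, Frappat and Ragoucy \cite{AFR} recovered its exchange function, though not its central terms, from traces bilinear in the Lax matrices on certain surfaces in parameter space. They asked whether the Lax operators have a $q$-bosonization, and what part Macdonald polynomials play. Earlier, Jimbo and Shiraishi \cite{JS} had conjectured that two eight-vertex vertex operators fuse to a DVA current with odd modes; see also \cite[\S2.4]{Shi}.

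The aim of this paper is to answer these questions at level one. For all $N$ we give free field formulas for the vertex operators of both types and prove their exchange relations. From them we build an irreducible representation of the $RLL$ relation, with exactly the normalization of \cite{AFR}. For $N=2$ we prove the Jimbo--Shiraishi conjecture. No surface condition is imposed.

The closest earlier work is that of Bershtein and Gonin \cite{BG1,BG2}. They realized the twisted DVA, and the twisted Fock modules of quantum toroidal $gl(1)$, by \emph{trigonometric} vertex operators. We start from the same Fock module and show that its own intertwiners are the \emph{elliptic} vertex operators. Our formula was suggested by the twists between coproducts of different slopes \cite{Neg,Zen}, by the fused currents of \cite{FJMM}, and by the projection method of \cite{EKP}. The difference operators that appear are of the kinds studied in \cite{CE,SV}. The proofs use no results from these papers.

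Section \ref{sect:setup} fixes notation and recalls the facts we need. Section \ref{sect:main} states the results, which are proved in Section \ref{sect:proof}. Section \ref{sect:conclu} lists what remains open. The appendix describes the $R$-matrix.

\section{The elliptic algebra and the Fock space\label{sect:setup}}

\subsection{The elliptic quantum algebra at level one}

Fix $N\ge2$, and let $\tau$, $\eta$ and $\tau^*=\tau-\eta$ lie in the upper half-plane. Put
\[
p=e^{2i\pi\tau},\qquad q=e^{i\pi\eta},\qquad Q=q^2,\qquad p^*=p/Q,\qquad \kk=\frac{1-Q^{-1}}{1-Q^{-N}} .
\]
\emph{Throughout, $p$ and $q$ are algebraically independent over $\mathbb Q$.}

If $A$ is a rational function of the parameters and spectral variables, $A^{[n]}$ is obtained by raising each of them to the power $n$. We set $\Exp[A]=\exp\sum_{n>0}A^{[n]}/n$, so that $\Exp[x]=(1-x)^{-1}$. We also write $\delta(x)=\sum_{n\in\ZZ}x^n$, $\Theta(x)=(x;Q^N)_\infty(Q^N/x;Q^N)_\infty$ and
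\[
\Xi_p(x)=\Exp\Big[(1-\kk)\frac{p-Q}{1-p}\,x\Big]
=\frac{(Qx;p,Q^N)_\infty(pQ^{N-1}x;p,Q^N)_\infty}{(Q^Nx;p,Q^N)_\infty(px;p,Q^N)_\infty}.
\]
Let $v_j$, $j\in\ZZ_N$, be a basis of $\CC^N$, and let $gv_j=\omega^jv_j$, $hv_j=v_{j-1}$, with $\omega=e^{2i\pi/N}$. With Belavin's matrix $B$ of Appendix \ref{app}, put
\begin{equation}\label{R}
R(z)=z^{1-N}\,\frac{\Xi_p(z^N)}{\Xi_p(z^{-N})}\,B(z|\tau,\eta),\qquad R^*(z)=R(z)\big|_{\tau\to\tau^*}.
\end{equation}
This is the unitary $R$-matrix of \cite{AFR} at spectral parameter $z^{N/2}$, up to a constant change of basis. The matrix $\widehat R$ used there differs from it by a scalar independent of $p$. So the defining relation of $\Aqp$ at $c=1$ is
\begin{equation}\label{RLL}
R_{12}(z)\,L_1(\zeta_1)L_2(\zeta_2)=L_2(\zeta_2)L_1(\zeta_1)\,R^*_{12}(z),\qquad z=\zeta_1/\zeta_2 .
\end{equation}
Exchange relations such as \eqref{RLL} have the following meaning. Each matrix element of a product converges when the ratio of the right argument to the left one is small, it extends meromorphically to $(\CC^*)^2$, and the relation holds between these extensions.

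\subsection{The Fock space}

We use two choices of a pair $(a,b)$, with $s=a^N$ and $t=b^N$:
\begin{align*}
\text{type I:}\quad&(a,b)=(e^{-2i\pi\tau/N},e^{2i\pi\tau^*/N}), &(s,t)&=(p^{-1},p^*),\\
\text{type II:}\quad&(a,b)=(e^{2i\pi\tau^*/N},e^{-2i\pi\tau/N}), &(s,t)&=(p^*,p^{-1}).
\end{align*}
In both cases $st=Q^{-1}$. Put $M=(1-s)(1-t)$ and $\bar M=QM$.

Let $\cF=\CC[\pp_1,\pp_2,\dots]=\bigoplus_d\cF_d$, with $\deg\pp_n=n$ and degree operator $\mathsf d$. Define
\[
\VV(A,A'|x)=\exp\Big(\sum_{n>0}\frac{A^{[n]}}n\,\pp_nx^n\Big)\exp\Big(\sum_{n>0}A'^{[n]}x^{-n}\frac{\partial}{\partial\pp_n}\Big).
\]
Then
\begin{equation}\label{wick}
\VV(A_1,A_1'|x_1)\,\VV(A_2,A_2'|x_2)=\Exp[A_1'A_2\,x_2/x_1]\;{:}\VV(A_1,A_1'|x_1)\VV(A_2,A_2'|x_2){:}\,.
\end{equation}
The Macdonald currents are
\[
D(w)=\sum_kD_kw^k=\VV(-1,M|w),\qquad D^*(w)=\sum_kD_k^*w^k=\VV(1,-\bar M|w).
\]
They do not depend on the type. We need two known facts.

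\smallskip\noindent
\textbf{(F1)} \cite{GHT,Mac}. The modified Macdonald polynomials $|\lambda\rangle$ form a basis of $\cF$, with $|\emptyset\rangle=1$ and
\[
D_0^*|\lambda\rangle=\varepsilon_\lambda|\lambda\rangle,\qquad\varepsilon_\lambda=1-\bar M\beta_\lambda,\qquad\beta_\lambda=\sum_{(i,j)\in\lambda}s^{1-j}t^{1-i}.
\]
The operator $\pp_1$ adds a box and $\partial/\partial\pp_1$ removes one, with all coefficients non-zero.

\smallskip\noindent
\textbf{(F2)} \cite{BS,Miki,FHHSY}. There are operators $H_n$ ($n\ne0$) of degree $nN$ and $E_k$ ($k\in\ZZ$) of degree $kN+1$, with $H_1=D_N$, $H_{-1}=Q^{-N}D^*_{-N}$, $E_0=\pp_1$ and
\begin{equation}\label{HE}
[H_n,E_k]=M^{[n]}E_{k+n},\qquad[H_n,H_m]=-n\,\delta_{n+m,0}\,(M/\kk)^{[n]}\quad(n>0).
\end{equation}
These are rescaled generators of the elliptic Hall algebra (quantum toroidal $gl(1)$), attached to the lattice points $n(N,1)$ and $(1,0)+k(N,1)$. The relations \eqref{HE} belong to its Drinfeld presentation in this basis of $\ZZ^2$. The constants are fixed by the case $n=\pm1$, which follows from \eqref{wick}. We put $E(w)=\sum_kE_kw^k$.

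\smallskip
Since $[\pp_1,D^*_k]=\bar MD^*_{k+1}$, the algebra generated by $E_0$ and $H_{\pm1}$ contains $D^*_{-1}=[\partial/\partial\pp_1,D_0^*]$ and
\begin{equation}\label{D0}
D_0^*=M^{-N}(\ad E_0)^NH_{-1}.
\end{equation}
The $\varepsilon_\lambda$ are distinct, so by (F1) \emph{the space $\cF$ is irreducible under $E_0$ and $H_{\pm1}$}.

By \eqref{HE}, $\cF=\CC[H_1,H_2,\dots]\otimes\cH$, where $\cH$ is the joint kernel of the $H_{-n}$, $n>0$. The space $\cH$ has the principal character of the basic $\widehat{sl}(N)$-module:
\begin{equation}\label{char}
\sum_d\dim\cH_d\;x^d=\prod_{n>0,\ N\nmid n}(1-x^n)^{-1}.
\end{equation}
We say that a series of operators $Z$ has \emph{charge} $\gamma$ if $[Z,H_n]=-\gamma^{[n]}Z$ for all $n\neq0$. Then $Z$ is a normal ordered exponential in the $H_n$ times an operator $\bar Z$ on $\cH$. If $Z'$ has charge $\gamma'$ and $\pi:\cF\to\cH$ is the natural projection, then
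\begin{equation}\label{strip}
\pi\,ZZ'\big|_{\cH}=\Exp\big[-\kk\,\gamma\,\gamma'^{[-1]}/M\big]\;\bar Z\bar Z'.
\end{equation}
For example, $E(w)$ has charge $M/w$.

\section{Main results\label{sect:main}}

The results are collected here, first for all $N$ and then for $N=2$. The proofs are in Section \ref{sect:proof}.

\subsection{Vertex operators}

For either type, define
\begin{gather*}
\varphi(x)=\VV\Big(\frac1{1-s^{-1}},\,t-1\,\Big|\,x\Big),\qquad V_n(x)={:}D(sx)D(s^2x)\cdots D(s^nx){:}\,,\\
c_n=\prod_{j=1}^n\frac{1-s^jt}{1-s^j}.
\end{gather*}
Write $\varphi[k]$ and $V_n[k]$ for the coefficients of $x^k$. Let $X(\zeta)=\sum_kX[k]\zeta^k$, where
\begin{equation}\label{X}
X[k]=a^{-\frac{k(k+1)}2}\,b^{-\mathsf d}\sum(-1)^\ell\Big(\prod_{i=1}^\ell c_{m_i}s^{n_ik_{i+1}}\Big)V_{m_1}[k_1]\cdots V_{m_\ell}[k_\ell]\,\varphi[k_{\ell+1}].
\end{equation}
Here $n_i=m_1+\dots+m_i$. The sum runs over $\ell\ge0$, $m_i\ge1$ and $k_i\in\ZZ$ such that
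\[
k_1+\dots+k_{\ell+1}=k,\qquad k_1+\dots+k_i>Nn_i\quad(1\le i\le\ell).
\]
It is thus a sum over lattice paths above a line of slope $N$. Only finitely many terms act non-trivially on a given vector. We also put
\[
y=-a^{N(N-1)/2}\zeta^N,\qquad\psi(x)=\sum_{n\ge0}\psi_nx^n=\frac{(1-x/t)(1-stx)}{(1-x)(1-sx)}.
\]

\begin{thm}[Free field vertex operators]\label{thm1}
The series $X(\zeta)$ is the unique series with $X[k]$ of degree $k$ and $X[0]|\emptyset\rangle=|\emptyset\rangle$ such that
\begin{align}
[X(\zeta),H_n]&=-(1-t^n)\,y^{-n}X(\zeta)\qquad(n\ne0),\label{XH}\\
X(\zeta)E(w)&=b^{-1}\psi(y/w)\,E(w)X(\zeta)-(1-t)\,\zeta^{-1}\delta\Big(\frac w{sy}\Big)X(a\zeta).\label{XE}
\end{align}
The lowest degree term of $X(\zeta)|\lambda\rangle$ is a non-zero multiple of $\zeta^{-\lambda_1}|\lambda_2,\lambda_3,\dots\rangle$.
\end{thm}

By \eqref{XH}, $X$ has charge $(1-t)/y$. So the two types give operators $\bar X_\rI$ and $\bar X_\rII$ on $\cH$. We arrange them into a column and a row:
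\[
\Phi(\zeta)=\sum_k\bar X_\rI[k]\,\zeta^k\,v_{-k},\qquad\Psi(\zeta)=\sum_k\bar X_\rII[k]\,\zeta^k\,v_k^{\,\mathrm t}.
\]
Let $\nu=a(a/b)^{(N-1)/2}$, with $(a,b)$ of type I.

\begin{thm}[Exchange relations]\label{thm2}
With $z=\zeta_1/\zeta_2$, $x=(\xi/\nu\zeta)^N$ and a constant $C\ne0$, we have
\begin{align}
R_{12}(z)\,(h\Phi)_1(\zeta_1)\,\Phi_2(\zeta_2)&=(h\Phi)_2(\zeta_2)\,\Phi_1(\zeta_1),\label{ZF1}\\
(\Psi h)_1(\zeta_1)\,\Psi_2(\zeta_2)&=-z^{N-2}\frac{\Theta(Qz^{-N})}{\Theta(Qz^N)}\,(\Psi h)_2(\zeta_2)\,\Psi_1(\zeta_1)\,R^*_{12}(z),\label{ZF2}\\
\bar X_\rI(\zeta)\bar X_\rII(\xi)&=C\Big(\frac\xi\zeta\Big)^{N-1}\frac{\Theta(Q/x)}{\Theta(x)}\,\bar X_\rII(\xi)\bar X_\rI(\zeta).\label{ZF3}
\end{align}
\end{thm}

For $N=2$ the scalar in \eqref{ZF2} is $-1$, and the three relations have the form conjectured in \cite{FIJKMY}. The two ground state sectors correspond to $\Phi$ and $h\Phi$.

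\subsection{The level one module}

As in \cite{FIJKMY}, where the formula is attributed to Miki, the Lax matrix is a product of two vertex operators.

\begin{thm}[Bosonization of the Lax matrix]\label{thm3}
The matrix elements of
\[
\frac{(x;Q^N)_\infty}{(Q^{N-1}x;Q^N)_\infty}\,\Phi(\zeta)\Psi(\xi),\qquad x=(\xi/\nu\zeta)^N,
\]
are Laurent polynomials. Its value $L(\zeta)$ at $\xi=\nu\zeta$ satisfies \eqref{RLL}. This makes $\cH$ an irreducible graded module of level one over $\Aqp$, with character \eqref{char}.
\end{thm}

\subsection{The deformed Virasoro algebra}

\begin{thm}[Jimbo--Shiraishi conjecture]\label{thm4}
Let $N=2$ and $\ft(\zeta)=Q\,\zeta\,\bar E(\zeta^2)$. Then
\begin{multline}\label{DVA}
F(\zeta_2^2/\zeta_1^2)\,\ft(\zeta_1)\ft(\zeta_2)-F(\zeta_1^2/\zeta_2^2)\,\ft(\zeta_2)\ft(\zeta_1)\\
=(1-p)(1-p^{*-1})\sum_{n\ \mathrm{odd}}\frac{q^n-q^{-n}}{q-q^{-1}}\Big(\frac{\zeta_2}{\zeta_1}\Big)^n,
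\end{multline}
where
\[
F(x)=\Exp\Big[\frac{(1-p)(1-p^{*-1})}{1+Q}\,x\Big].
\]
The current $\ft$ is a fusion of vertex operators of either type. Namely, let $r=\zeta_2^2/\zeta_1^2$ and consider
\begin{align*}
\Xi_p(r)^{-1}\bar X_\rI(\zeta_1)\bar X_\rI(\zeta_2)&\quad\text{at } r=Q^{-1}\text{ and }r=Q^{-1}p^{-1},\\
\bar X_\rII(\zeta_1)\bar X_\rII(\zeta_2)&\quad\text{at } r=Q\text{ and }r=Qp^{*-1}.
\end{align*}
In each line, for a suitable sign of $\zeta_2/\zeta_1$, the residue at the first point is a non-zero scalar. The residue at the second point is a non-zero multiple of $\ft(\mathrm{const}\cdot\zeta_1)$.
\end{thm}

\begin{rmk}
Relation \eqref{DVA} is the DVA of \cite{SKAO} with odd modes. The scalar residues are inversion relations. By Theorem \ref{thm3} and the density theorem, each mode of $\ft$ agrees on any finite-dimensional subspace of $\cH$ with a polynomial in the modes of $L$. In this sense the full DVA lies in the elliptic algebra.
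\end{rmk}

\section{Technical proofs\label{sect:proof}}

\subsection{A factorization problem\label{sect:fact}}

Let $Tx=sxT$. We consider formal sums $Z=\sum_{n\ge n_0}\sum_kZ_{k,n}x^kT^n$, where $Z_{k,n}$ is an operator on $\cF$ of degree $k+\mathrm{const}$. We call $k-nN$ the \emph{excess}, and write $Z^{(j)}$ for the part of excess $j$.

A product $ZZ'$ is defined if the excess is bounded below in $Z$ or bounded above in $Z'$, because its coefficients are then finite sums on each vector. The triple products below are associative for the same reason. If the excess in $Z$ is bounded below, $Z\cdot\varphi=\sum Z_{k,n}x^k\varphi(s^nx)$ is also defined.

Let $W=\sum_{n\ge0}c_nV_n(x)T^n$. Define $J=\sum_{n\ge0}J_n(x)T^n$ by
\[
J_0=1,\qquad J_n(x)=-\Big[\sum_{j=1}^nc_jJ_{n-j}(x)V_j(s^{n-j}x)\Big]_{>nN},
\]
where the bracket keeps the powers $x^k$ with $k>nN$. Then $J-1$ has excess $>0$ and $JW$ has excess $\le0$. Unfolding the recursion shows that the sum in \eqref{X} is the coefficient of $x^k$ in $J\cdot\varphi$. Moreover,
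\begin{equation}\label{uniq}
\text{if $Z$ has excess $\ge0$ and $ZW$ has excess $\le0$, then $Z=Z^{(0)}J$.}
\end{equation}
Indeed, the lowest power of $T$ in $Z-Z^{(0)}J$ would have excess both $>0$ and $\le0$.

Put $K^+(x)=\VV(t^{-1}-s,0|x)$ and $K^-(x)=\VV(0,M-\bar M|x)$. By \eqref{wick},
\[
\varphi\,\pp_1=Y_0\cdot\varphi,\qquad\varphi\,D(w)=Y(w)\cdot\varphi,\qquad\varphi\,D^*(w)=Y^*(w)\cdot\varphi,
\]
where
\begin{align*}
Y_0&=\pp_1-(1-t)x^{-1},\\
Y(w)&=t\psi(x/w)D(w)+(1-t)\,\delta(w/x)\,T^{-1},\\
Y^*(w)&=t^{-1}D^*(w)+(1-t^{-1})\,\delta(tw/x)\,K^+(x)T.
\end{align*}
Let $\tilde Y(w)$ be $Y(w)$ with $\psi(x/w)$ expanded in powers of $w/x$, and let
\[
\tilde Y^*(w)=t^{-1}D^*(w)+(1-t^{-1})\,\delta\big(w/(sx)\big)K^-(sx)T.
\]

\begin{lem}\label{lemW}
We have $Y_0W=WY_0$, $\ Y(w)W=W\tilde Y(w)$ and $\ Y^*(w)W=W\tilde Y^*(w)$.
\end{lem}

\begin{proof}
Note that $V_n(x)=\VV(-s-\dots-s^n,\,(1-t)(s^{-n}-1)\,|\,x)$. The first identity follows from
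\[
[V_nT^n,\pp_1]=(1-t)(s^{-n}-1)x^{-1}V_nT^n=(1-t)[V_nT^n,x^{-1}].
\]

Let $u=x/w$. By \eqref{wick}, $t\psi(u)D(w)V_n(x)$ and $V_n(x)D(w)\,t\psi(s^nu)$ are equal to ${:}D(w)V_n(x){:}$ times the expansions at $u=0$ and $u=\infty$ of
\[
\frac{t(1-u/t)(1-s^{n+1}tu)}{(1-u)(1-s^{n+1}u)}.
\]
Hence $c_n$ times their difference is
\[
-(1-t)\,c_{n+1}\big(\delta(u)V_{n+1}(x/s)-\delta(s^{n+1}u)V_{n+1}(x)\big).
\]
This cancels the coefficient of $T^n$ in $[(1-t)\delta(w/x)T^{-1},W]$, which proves the second identity.

Likewise, $D^*(w)V_n(x)$ and $V_n(x)D^*(w)$ involve the two expansions of
\[
\frac{(1-u)(1-s^nu/t)}{(1-u/t)(1-s^nu)}.
\]
For $n\ge1$ this gives
\[
c_n[D^*(w),V_n(x)]=(1-t)\,c_{n-1}\big(\delta(u/t)K^+(x)V_{n-1}(sx)-\delta(s^nu)V_{n-1}(x)K^-(s^nx)\big),
\]
which is the third identity.
\end{proof}

Let $Y$ be the coefficient of $w^N$ in $Y(w)$, or of $w^{-N}$ in $Y^*(w)$, and let $\tilde Y$ be the corresponding coefficient with a tilde. Then $Y$ has excess $\ge0$ and $\tilde Y$ has excess $\le0$. Since $(JY)W=(JW)\tilde Y$, property \eqref{uniq} gives
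\begin{equation}\label{JY}
JY=Y^{(0)}J.
\end{equation}
For the rest of this subsection put $y=-Tx^N$, so that $yx=sxy$. Then \eqref{JY} gives
\begin{equation}\label{JH}
(J\cdot\varphi)H_{\pm1}=\big(t^{\pm1}H_{\pm1}-(1-t^{\pm1})y^{\mp1}\big)\cdot(J\cdot\varphi).
\end{equation}

Next, $[J,Y_0]$ has excess $\ge0$, and $[J,Y_0]W=[JW,Y_0]$ has excess $\le0$. By \eqref{uniq},
\[
JY_0=\big(Y_0-(1-t)[J^{(1)},x^{-1}]\big)J.
\]
Write $J^{(1)}=\sum_{n\ge1}\rho_nxy^n$. The excess one part of \eqref{JY} for $D_N$ reads
\[
t\psi_1xD_{N+1}=[\,tH_1-(1-t)y^{-1},\,J^{(1)}].
\]
As $D_{N+1}=E_1$, this means $M\rho_1=-st\psi_1E_1$ and $M\rho_{n+1}=st[H_1,\rho_n]$. Hence $\rho_n=-(st)^n\psi_1E_n/M$. Using $\psi_n=\psi_1(1-s^n)/(1-s)$ for $n\ge1$, we obtain
\begin{equation}\label{JE}
(J\cdot\varphi)E_0=\Big(\sum_{n\ge0}\psi_n(ty)^nE_n-(1-t)x^{-1}\Big)\cdot(J\cdot\varphi).
\end{equation}

The linear map $x^k\mapsto a^{-k(k+1)/2}\zeta^k$ turns $-Tx^N$ into multiplication by $-a^{N(N-1)/2}\zeta^N$. It turns $x^{-1}$ into $f(\zeta)\mapsto\zeta^{-1}f(a\zeta)$. Apply this map and multiply on the left by $b^{-\mathsf d}$. Then \eqref{JH} becomes \eqref{XH} for $n=\pm1$, and \eqref{JE} becomes the coefficient of $w^0$ in \eqref{XE}.

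For any series $Z(\zeta)$, let $\cR_k(Z)$ be the coefficient of $w^k$ in the difference of the two sides of \eqref{XE}, with $Z$ in place of $X$. From \eqref{HE},
\begin{multline}\label{Rk}
[\cR_k(Z),H_n]=\cR_k\big([Z,H_n]+(1-t^n)y^{-n}Z\big)\\
-(1-t^n)y^{-n}\cR_k(Z)-M^{[n]}\cR_{k+n}(Z).
\end{multline}
Taking $Z=X$ and $n=\pm1$, we get $\cR_k(X)=0$ for all $k$ by induction. This proves \eqref{XE}.

\subsection{The Macdonald operator; proof of Theorem \ref{thm1}}

Let $X_1,X_2$ be two of our operators, each of either type, with data $a_i,b_i,s_i,t_i,y_i,\psi^{(i)}$. Let $T_i$ multiply $\zeta_i$ by $a_i$. Let $\cV$ be the span of the series $\zeta_1^mu(\zeta_2/\zeta_1)$, where $u$ is a formal Laurent series. The relations just proved show that $Z=X_1(\zeta_1)X_2(\zeta_2)$ is a map $\cF\to\prod_d\cV\otimes\cF_d$ with
\begin{equation}\label{cov}
ZH_{\pm1}=(H_{\pm1}+\fh_\pm)Z,\qquad ZE_0=\Big(\fe+(b_1b_2)^{-1}\sum_{n\ge0}\theta_nE_n\Big)Z.
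\end{equation}
Here $\sum_n\theta_nw^{-n}=\psi^{(1)}(y_1/w)\psi^{(2)}(y_2/w)$, and
\begin{align*}
\fh_\pm&=-\sum_{i}(1-t_i^{\pm1})y_i^{\mp1},\\
\fe&=-(1-t_1)\,b_2^{-1}\psi^{(2)}\Big(\frac{y_2}{s_1y_1}\Big)\zeta_1^{-1}T_1-(1-t_2)\,\zeta_2^{-1}T_2.
\end{align*}
We call any map satisfying \eqref{cov} \emph{covariant}. The case of a single operator is included: drop $\zeta_1$ and set $b_1=t_1=1$. Since $\cF$ is irreducible, a covariant map is either zero or injective.

By \eqref{D0}, a covariant map satisfies $ZD_0^*=\mathbb DZ$. Here $\mathbb D$ is obtained by inserting the operators on the right of \eqref{cov} into \eqref{D0}. Every term of $\mathbb D$ that contains some $E_n$ with $n\ge1$ raises the degree in $\cF$. Therefore
\begin{align*}
\mathbb D&=\fm+(t_1t_2)^{-1}D_0^*+(\text{terms raising the degree in }\cF),\\
\fm&=M^{-N}(\ad\fe)^N\fh_-.
\end{align*}

The operator $\fm$ is triangular in a similar way. The second term of $\fe$ lowers the exponent of $\zeta_2$ by one. The first term is a multiple of $\zeta_1^{-1}T_1$, plus terms that raise this exponent by at least $N$. Also $\big(\ad(-(1-t_i)\zeta_i^{-1}T_i)\big)^Ny_i=-M^NT_i^N$. It follows that
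\[
\fm=(1-t_2^{-1})T_2^N+t_2^{-1}(1-t_1^{-1})T_1^N+(\text{terms raising the exponent of }\zeta_2).
\]
Define the \emph{leading term} of a vector by taking first the least degree in $\cF$, then the least exponent of $\zeta_2$. Then $\mathbb D$ is triangular, and its diagonal entry on $\zeta_1^k\zeta_2^l|\mu\rangle$ is
\[
\varepsilon(k,l,\mu)=(1-t_2^{-1})s_2^l+t_2^{-1}(1-t_1^{-1})s_1^k+(t_1t_2)^{-1}\varepsilon_\mu.
\]

We need to know when $\varepsilon(k,l,\mu)=\varepsilon_\lambda$. Write $\varepsilon(k,l,\mu)=1-\bar M\beta$ and compare monomials in $s$ and $t$.
\begin{itemize}
\item[(A)] For one operator, $\beta=\frac{1-s^l}{1-s^{-1}}+t^{-1}\beta_\mu$. The only solution is $l=-\lambda_1$, $\mu=(\lambda_2,\lambda_3,\dots)$.
\item[(B)] For two operators of the same type, $\beta=\frac{1-s^l}{1-s^{-1}}+t^{-1}\frac{1-s^k}{1-s^{-1}}+t^{-2}\beta_\mu$. For $\lambda=(\lambda_1,\lambda_2)$ the only solution is $(k,l,\mu)=(-\lambda_2,-\lambda_1,\emptyset)$.
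\item[(C)] For different types, with $(s_1,t_1)=(s,t)$, we have $\beta=\frac{1-t^l}{1-t^{-1}}+s^{-1}\frac{1-s^k}{1-s^{-1}}+Q\beta_\mu$. For $\lambda=(1)$ the only solution is $(k,l,\mu)=(0,-1,\emptyset)$.
\end{itemize}

\begin{lem}\label{lemM}
{\rm(a)} In each of the three cases, covariant maps are unique up to a scalar.

{\rm(b)} In case {\rm(B)} or {\rm(C)}, let $\cP\subset\cV$ be a graded subspace, stable under $\fe$, $\fh_\pm$ and the $\theta_n$, on which $\fm$ acts locally finitely. Suppose that $\cP$ contains an element with leading term $\zeta_1^k\zeta_2^l$, where $(k,l,\emptyset)$ is one of the solutions listed. Then all matrix elements of a covariant map lie in $\cP$.
\end{lem}

\begin{proof}
The leading term of an eigenvector of $\mathbb D$ with eigenvalue $\varepsilon_\lambda$ must be the listed solution. So this eigenspace has dimension at most one. It contains $Z|\lambda\rangle$, and (a) follows.

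For (b), the given element generates a finite-dimensional $\fm$-stable subspace. This subspace contains an eigenvector $f$ of $\fm$ with the same leading term. For $\mu\ne\emptyset$, the operator $\fm+(t_1t_2)^{-1}\varepsilon_\mu-\varepsilon_\lambda$ is injective and locally finite on $\cP$, hence bijective. So $f|\emptyset\rangle$ extends, degree by degree, to an eigenvector of $\mathbb D$ in $\prod_d\cP\otimes\cF_d$. By uniqueness, $Z|\lambda\rangle$ lies in this space. By \eqref{cov}, the vectors that $Z$ maps into this space form a submodule of $\cF$. It is non-zero, so it is all of $\cF$.
\end{proof}

We can now finish the proof of Theorem \ref{thm1}. Let $X_n=[X,H_n]+(1-t^n)y^{-n}X$. By \eqref{Rk} and \eqref{HE}, $X_n$ is covariant, hence a multiple of $X$. But the coefficient of $\zeta^k$ in $X_n$ has degree $k+nN$. So $X_n=0$, which is \eqref{XH}. Uniqueness and the statement on the lowest term follow from Lemma \ref{lemM}(a) and (A). \qed

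\subsection{Two operators of the same type\label{sect:same}}

Put $z=\zeta_1/\zeta_2$, $r=y_2/y_1=z^{-N}$ and
\begin{equation}\label{G}
G(r)=\Exp\Big[\frac{1-t^{-1}}{s-1}\,r\Big],\qquad\text{so that}\quad\frac{G(sr)}{G(r)}=\frac{1-r/t}{1-r}.
\end{equation}
The function $G$ is meromorphic on $\CC$. On $f=G(r)^{-1}X(\zeta_1)X(\zeta_2)$, the operator $\fe$ acts as
\begin{equation}\label{esame}
\fe'=-(1-t)\Big(b^{-1}\frac{y_1-ty_2}{y_1-y_2}\,\zeta_1^{-1}T_1+t^{-1}\frac{y_2-ty_1}{y_2-y_1}\,\zeta_2^{-1}T_2\Big).
\end{equation}

To a function $f(\zeta_1,\zeta_2)$ we attach a vector $\ff$, by sorting exponents modulo $N$ as in $\Phi$ and $\Psi$. It is a column in type I and a row in type II. Multiplying $f$ by $\zeta_i^{-1}$ multiplies $\ff$ by $\zeta_i^{-1}h_i^{-1}$, on the left in type I and on the right in type II. Let $\ff^\sigma$ be $\ff$ with both the variables and the tensor factors exchanged. Define
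\begin{align*}
S_\rI(z)&=B(z|\tau,\eta-\tau), &\Sigma_\rI&=\{ts^k:k\ge1\},\\
S_\rII(z)&=B(z|\tau^*,\eta+\tau^*), &\Sigma_\rII&=\{t^{-1}s^{-k}:k\ge1\}.
\end{align*}
In both types $S$ has simple poles, located at $z^N\in ts^\ZZ$. By \eqref{B2},
\begin{equation}\label{Sa}
S_\rI(az)=(t/b)\,h_1S_\rI(z)h_1^{-1},\qquad S_\rII(az)=(b/t)\,h_1^{-1}S_\rII(z)h_1.
\end{equation}

Let $\cP$ be the span of the homogeneous meromorphic functions $f$ on $(\CC^*)^2$ with the following properties. They have at most simple poles at $r\in\Sigma$, at most a pole at $\zeta_2/\zeta_1=0$, and no other poles, and they satisfy
\begin{equation}\label{RH}
S_\rI(z)\,\ff=\ff^\sigma\quad(\text{type I}),\qquad\ff=\ff^\sigma S_\rII(z)\quad(\text{type II}).
\end{equation}

\begin{prop}\label{propsame}
The elements of $\cP$ of fixed degree and bounded pole order at $\zeta_2/\zeta_1=0$ form a finite-dimensional space. All matrix elements of $G(r)^{-1}X(\zeta_1)X(\zeta_2)$ lie in $\cP$.
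\end{prop}

\begin{proof}
\emph{Stability.} Clearly $\cP$ is stable under multiplication by symmetric Laurent polynomials in $y_1,y_2$. This covers $\fh_\pm$ and the $\theta_n$. By \eqref{Sa} and $[S,h\otimes h]=0$, the operator $\fe'$ preserves \eqref{RH}.

The shifts $T_i$ create one new pole, at $r=t$ in type I and at $r=t^{-1}$ in type II. A numerator in \eqref{esame} cancels it. There remains a possible simple pole at $z^N=1$. Since $S(1)=P$, equation \eqref{RH} says that the residue at $z=1$ equals its own negative, so it vanishes. The other roots of $z^N=1$ follow on replacing $\zeta_1$ by $\omega^j\zeta_1$. Thus $\fe'\cP\subset\cP$.

\emph{Finiteness and non-vanishing.} In a fixed degree, $f$ is described by $N$ functions of $r$, which form a vector $u(r)$. By \eqref{B1} and \eqref{B2}, equation \eqref{RH} takes the form $u(1/r)=A(r)u(r)$. Here $A$ is meromorphic on $\CC^*$ and $A(1/r)A(r)=1$. Near $r=0$, the poles of $A$ are simple and lie in $\Sigma^{-1}$.

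Consider the local meromorphic vectors $u$ such that $u$ has at most simple poles on $\Sigma$, and $Au$ has at most simple poles on $\Sigma^{-1}$. They form a vector bundle of rank $N$ on $\CC^*$. Near $0$ the only condition is that $u$ be holomorphic, and near $\infty$ that $Au$ be holomorphic. So the bundle extends to $\mathbb P^1$.

Its sections with poles of order at most $m$ at $0$ and $\infty$ form a finite-dimensional space, which is non-zero for large $m$. The solutions of \eqref{RH} are the sections fixed by the involution $u(r)\mapsto A(1/r)u(1/r)$. Multiplication by $r-1/r$ turns anti-invariant sections into invariant ones. This proves the first statement, and shows that $\cP\ne0$.

\emph{Conclusion.} By the first statement and triangularity, $\fm$ is locally finite on $G\cP$. Multiply a non-zero homogeneous element of $\cP$ by $(y_1y_2)^{-m}(y_1^{-1}+y_2^{-1})^{m'}$, with $m'\gg m\gg0$. Its leading term becomes $\zeta_1^{-\lambda_2}\zeta_2^{-\lambda_1}$ with $\lambda_1\ge\lambda_2\ge0$. Now apply Lemma \ref{lemM}(b) to $G\cP$.
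\end{proof}

\subsection{Operators of different types}

Let $X(\zeta)$ have parameters $(a,b)$ and let $X'(\xi)$ have parameters $(b,a)$. Put $y'=-b^{N(N-1)/2}\xi^N$ and, in this subsection, $r=y'/y$.

\begin{prop}\label{propmix}
For some constant $C\ne0$,
\begin{equation}\label{mix}
\Lambda(\zeta,\xi):=\Big(1-\frac rs\Big)X(\zeta)X'(\xi)=C\Big(\frac\xi\zeta\Big)^{N-1}\Big(1-\frac1{tr}\Big)X'(\xi)X(\zeta).
\end{equation}
The matrix elements $f$ of $\Lambda$ are Laurent polynomials, and they satisfy
\begin{equation}\label{qi}
(a\zeta)^{-1}f(a\zeta,\xi)=(t\xi)^{-1}f(\zeta,b\xi)\qquad\text{whenever }r=s/t.
\end{equation}
\end{prop}

\begin{proof}
Conjugate the operators $\fe$ of the two products by the scalar factors in \eqref{mix}. In both cases the result is
\[
\fe'=-\frac{(1-t)\,a^{-1}(1-tr)\,\zeta^{-1}T_\zeta+(1-s)(1-r/s)\,\xi^{-1}T_\xi}{1-tr/s},
\]
where $T_\zeta$ multiplies $\zeta$ by $a$ and $T_\xi$ multiplies $\xi$ by $b$. The other terms of \eqref{cov} also agree for the two products.

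Let $\cP'$ be the space of Laurent polynomials satisfying \eqref{qi}. This condition says exactly that $\fe'f$ has no pole. On $r=s/t$ we find
\begin{align*}
(\fe'f)(a\zeta,\xi)&=(st-1)(t\xi)^{-1}f(a\zeta,b\xi),\\
(\fe'f)(\zeta,b\xi)&=(st-1)(a\zeta)^{-1}f(a\zeta,b\xi).
\end{align*}
Hence $\fe'f\in\cP'$. The $\fh_\pm$ and $\theta_n$ are polynomials in the functions $(1-t^n)y^{-n}+(1-s^n)y'^{-n}$, $n\ne0$. These take equal values at the two points in \eqref{qi}, so they also preserve $\cP'$.

The operator $\fm$ does not lower the least exponent of $\xi$. By symmetry it does not lower that of $\zeta$. So it is locally finite on $\cP'$. Finally, $\xi^{-1}(1-r/s)(1-tr)\in\cP'$.

By Lemma \ref{lemM}(b) in case (C), the matrix elements of $\Lambda$ lie in $\cP'$. Exchanging $a$ and $b$, those of the right side of \eqref{mix} are Laurent polynomials too. Both sides are non-zero and covariant for the same operators. They are therefore proportional, by Lemma \ref{lemM}(a).
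\end{proof}

\subsection{Proof of Theorem \ref{thm2} and of the $RLL$ relation}

Propositions \ref{propsame} and \ref{propmix} attach a scalar factor $\Exp[A]$ to each pair of operators. It is $G(r)$ for equal types and $(1-y'/sy)^{-1}$ for different types. In each case the contraction \eqref{strip} is $\Exp[\kk A]$. So \emph{passing from $\cF$ to $\cH$ replaces each scalar factor $\Exp[A]$ by $\Exp[(1-\kk)A]$}.

With $r=z^{-N}$, this rule turns $G_\rI$ into $\Xi_p$. It turns $G_\rII$ into $\mathcal E/\Xi_{p^*}$, where
\[
\mathcal E(r)=\Exp[-(1-\kk)(1+Q)r],\qquad\frac{\mathcal E(r)}{\mathcal E(1/r)}=-r\,\frac{\Theta(Qr)}{\Theta(Q/r)}.
\]
Write $B=B(z|\tau,\eta)$ and $B^*=B(z|\tau^*,\eta)$. By \eqref{B3},
\begin{equation}\label{SB}
S_\rI=z^{1-N}h_2^{-1}Bh_1,\qquad S_\rII=z^{N-1}h_2B^*h_1^{-1}.
\end{equation}
Substituting in \eqref{RH} gives \eqref{ZF1} and \eqref{ZF2}.

For $X=X_\rI$ we have $y'/sy=x$, and
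\[
\Exp[(1-\kk)x]=\frac{(Q^{N-1}x;Q^N)_\infty}{(x;Q^N)_\infty}.
\]
So \eqref{mix} gives \eqref{ZF3}, as well as the first statement of Theorem \ref{thm3}.

We turn to \eqref{RLL}. Consider a matrix element $\Omega$ of
\[
\prod_{i,j=1}^2\Big(1-\frac{py'_j}{y_i}\Big)\;X_\rI(\zeta_1)X_\rI(\zeta_2)X_\rII(\xi_1)X_\rII(\xi_2).
\]
The exponent of $\xi_2$ and the total degree in $\xi_1,\xi_2$ are bounded below. By \eqref{mix} we can move both $X_\rI$ to the right, so the same holds for $\zeta_2$ and for $\zeta_1,\zeta_2$. As $\Omega$ is homogeneous, only finitely many bidegrees occur.

By Proposition \ref{propsame}, the coefficients of $\Omega$ with respect to the $\xi$'s lie in a finite-dimensional subspace of $G_\rI\cP_\rI$. Those with respect to the $\zeta$'s lie in a finite-dimensional subspace of $G_\rII\cP_\rII$. Hence $\Omega$ is a finite sum
\[
\Omega=\sum(G_\rI f_\rI)(\zeta_1,\zeta_2)\;(G_\rII f_\rII)(\xi_1,\xi_2),\qquad f_\rI\in\cP_\rI,\ f_\rII\in\cP_\rII.
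\]
On the other hand, one application of \eqref{mix} shows that $\Omega$ is the matrix element of
\[
C\Big(\frac{\xi_1}{\zeta_2}\Big)^{N-1}\Big(1-\frac{py_2'}{y_1}\Big)\Big(1-\frac{y_2}{p^*y_1'}\Big)\Lambda(\zeta_1,\xi_1)\Lambda(\zeta_2,\xi_2).
\]

Sort the exponents modulo $N$, and then set $\xi_i=\nu\zeta_i$. Let $\mathcal L(\zeta)$ be the matrix of operators on $\cF$ obtained in this way from $\Lambda$. The monomial prefactor shifts two indices, and we get
\begin{gather*}
\sum\ff_\rI\,\ff_\rII=C'\,\frac{z^{N-1}}{\Gamma(r)}\;h_2\,\mathcal L_1(\zeta_1)\mathcal L_2(\zeta_2)\,h_1^{-1},\\
\Gamma(r)=\frac{G_\rI(r)G_\rII(r)}{(1-r)(1-Qr)},
\end{gather*}
with $C'\neq0$. This proves convergence and meromorphic continuation.

By \eqref{RH}, $S_\rI\,\ff_\rI\ff_\rII=\ff_\rI^\sigma\ff_\rII^\sigma\,S_\rII$. With \eqref{SB}, this reads
\[
\Gamma(r)^{-1}B\,\mathcal L_1(\zeta_1)\mathcal L_2(\zeta_2)=\Gamma(1/r)^{-1}\mathcal L_2(\zeta_2)\mathcal L_1(\zeta_1)\,B^*.
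\]
Finally,
\[
\Gamma(r)=\Exp\Big[\Big(\frac{p-Q}{1-p}-\frac{p^*-Q}{1-p^*}\Big)r\Big].
\]
On passing to $\cH$, $\mathcal L$ becomes $L$ and $\Gamma$ becomes $\Xi_p/\Xi_{p^*}$. In view of \eqref{R}, this is \eqref{RLL}. \qed

\subsection{Irreducibility}

The next proposition completes the proof of Theorem \ref{thm3}.

\begin{prop}\label{propirr}
The space $\cH$ is irreducible under the modes of $\bar X$, of either type. It is also irreducible under the modes of $L$.
\end{prop}

\begin{proof}
A submodule $\cH'$ gives a submodule $\CC[H_1,H_2,\dots]\otimes\cH'$ of $\cF$. So it suffices to treat $X$ and $\mathcal L$ on $\cF$.

By the density theorem, a family of homogeneous operators acts irreducibly if and only if its words of degree $m$ span $\bigoplus_{i\le d}\operatorname{Hom}(\cF_i,\cF_{i+m})$, for all $d$ and $m$. Each such condition is the non-vanishing of some determinant. These determinants are rational functions of $a^{1/2},b^{1/2}$ with algebraic coefficients. So it is enough to check irreducibility at one point where they are regular.

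Take $a$ transcendental and $b=1/a$. Then $c_n=0$ for $n\ge1$, and $J=1$. In the variables $\pp_n/(1-s^{-n})$, the $\varphi[k]$ are the Bernstein operators on Schur functions \cite[I.5]{Mac}. Each inserts a particle in the Maya diagram and then shifts the diagram by one step.

Let $|\lambda|\le d$. Filling all holes of $\lambda$ below position $d$ sends the Schur function of $\lambda$ to $\pm1$. It kills all other Schur functions of degree at most $d$. Every Schur function is obtained from $1$ by Bernstein operators. This settles the case of $X$.

Now consider $\mathcal L$. Its modes span the same space as those of the $\Lambda(\zeta,\omega^j\nu\zeta)$, $j\in\ZZ_N$. By \eqref{qi}, this space contains the modes of
\[
\frac{\Lambda(\zeta,\omega^j\nu\zeta)-\Lambda(\zeta,\omega^j\nu\zeta/ab)}{ab-1}.
\]
These are regular at $ab=1$, where they become the modes of $\xi\partial_\xi\Lambda$ at $\xi=\omega^js\zeta$. At that point, in terms of free fermions $\chi_k,\chi_l^*$,
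\[
\Lambda(\zeta,\xi)=\big(1-(\xi/s\zeta)^N\big)\sum_{k,l}a^{(l(l-1)-k(k-1))/2}\,\zeta^k(\xi/s)^{-l}\,\chi_k\chi_l^*.
\]
The powers of $a$ are removed by a diagonal conjugation. Modulo scalars we thus obtain all the operators $\sum_{l\equiv i\ (N)}{:}\chi_{l+m}\chi_l^*{:}$. They generate the level one action of $\widehat{gl}(N)$ on the charge zero Fock space, which is irreducible \cite{KR}.
\end{proof}

\subsection{Proof of Theorem \ref{thm4}}

Let $N=2$, so that $\kk=Q/(1+Q)$. We treat both types at once. Put $(i,j)=(2,1)$ in type I and $(i,j)=(1,2)$ in type II, and write $\zeta=\zeta_j$, $y=y_j$. By Proposition \ref{propsame}, the poles of $f=G(r)^{-1}X(\zeta_1)X(\zeta_2)$ lie at $\zeta_i/\zeta_j=\pm a^kb$, $k\ge1$. Fix a sign, let $O_k(\zeta)$ be the corresponding residues, and put $O_0=0$. The charge of $O_k$ is $(1-t)(1+s^{-k}t^{-1})/y$.

Commute $E(w)$ through $f$ using \eqref{XE}. The delta function terms have the coefficients that appear in \eqref{esame}. Taking residues gives, for $k\ge1$,
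\begin{multline}\label{OE}
O_k(\zeta)E(w)-t^{-1}\psi(y/w)\,\psi(s^kty/w)\,E(w)O_k(\zeta)\\
=\zeta^{-1}\Big(A_k\,\delta\Big(\frac w{s^{k+1}ty}\Big)O_{k+1}(\zeta)+A'_k\,\delta\Big(\frac w{sy}\Big)O_{k-1}(a\zeta)\Big),
\end{multline}
where $A_k$ and $A'_k$ are constants and $A_k\ne0$.

\smallskip\noindent
\emph{Step 1: $O_1\ne0$ for some choice of sign.} The vacuum matrix element of $\ff$ tends to $v_0\otimes v_0$ as $\zeta_2/\zeta_1\to0$. By \eqref{Sa}, the residues of $S$ along an $a$-orbit of poles are multiples of the conjugates, by powers of $h_1$, of one non-zero matrix. This matrix commutes with $h\otimes h$, so one of the conjugates does not annihilate $v_0\otimes v_0$. By \eqref{RH}, $f$ therefore has a pole. But by \eqref{OE}, $O_1=0$ would force all $O_k$ with the same sign to vanish. We fix the sign so that $O_1\ne0$.

\smallskip\noindent
\emph{Step 2: $\bar O_1$ is a non-zero scalar.} Let $X'(\xi)$ be the operator of the other type. By \eqref{mix},
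\begin{align*}
\Omega:&=\Big(1-\frac{y'}{sy_1}\Big)\Big(1-\frac{y'}{sy_2}\Big)f\,X'(\xi)\\
&=\frac{C^2\xi^2}{\zeta_1\zeta_2}\Big(1-\frac{y_1}{ty'}\Big)\Big(1-\frac{y_2}{ty'}\Big)X'(\xi)\,f.
\end{align*}
So the matrix elements of $\Omega$ are Laurent polynomials in $\xi$ with coefficients in $\cP$.

We can also write $\Omega$ as a scalar factor times $X(\zeta_1)\Lambda(\zeta_2,\xi)$, or as a scalar factor times $\Lambda(\zeta_1,\xi)X(\zeta_2)$. On the locus $y'=sy_i/t$, equations \eqref{qi} and \eqref{G} then show that the values of $\Omega$ at $(a\zeta_i,\xi)$ and at $(\zeta_i,b\xi)$ agree up to a constant. Elements of $\cP$ have no pole at $y_i=ty_j$. Hence the residue of $\Omega$ at $y_i=sty_j$ vanishes when $y'=sy$.

We may therefore divide this residue by $1-y'/sy$. Since $\xi^2/\zeta^2$ is proportional to $y'/y$, we obtain
\[
\Big(1-\frac{y'}{s^2ty}\Big)O_1(\zeta)X'(\xi)=c\,\Big(1-\frac y{ty'}\Big)X'(\xi)O_1(\zeta),
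\]
with a constant $c\ne0$. The two linear factors are the inverses of the contractions \eqref{strip}. Thus $\bar O_1\bar X'=c\,\bar X'\bar O_1$.

By Proposition \ref{propirr}, any non-zero mode of $\bar O_1$ is bijective, so it has degree zero. Acting on the vacuum gives $c=1$. Schur's lemma now shows that $\bar O_1$ is a scalar.

\smallskip\noindent
\emph{Step 3: fusion.} Take $k=1$ in \eqref{OE} and pass to $\cH$ by \eqref{strip}. The scalar factors of the two terms on the left become the two expansions of
\[
\frac{1-Q^2w/y}{1-w/(s^2ty)}.
\]
By Step 2, the left side is then $(1-t^{-1})\,\delta(w/s^2ty)\,\bar O_1\bar E(w)$. Hence $\bar O_2(\zeta)$ is a non-zero multiple of $\zeta\bar E(s^2ty)$.

On $\cH$, the factor $G_\rI$ becomes $\Xi_p$. The factor $G_\rII$ becomes $\mathcal E/\Xi_{p^*}$, which is regular and non-zero at $r=Q$ and $r=Q/p^*$. This proves the statements on residues.

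\smallskip\noindent
\emph{Step 4: the quadratic relation.} Take $k=2$ in \eqref{OE}, and put $w_1=s^2ty$, $u=w/w_1$. On $\cH$, the scalar factors on the left become $F(u)$ and $F(1/u)$, times the two expansions of $(1-Qu)/(1-u/s)$. The term in $O_3$ is supported at $u=s$. The term in $O_1$ is a scalar supported at $u=Q$.

Multiplying by $1-u/s$, we find $(1-Qu)\Delta=\mathrm{const}\cdot w_1^{-1}\delta(u/Q)$, where
\[
\Delta=F(u)\,\bar E(w_1)\bar E(w)-F(1/u)\,\bar E(w)\bar E(w_1).
\]
So $\Delta$ is a scalar multiple of $w_1^{-1}\delta(u/Q)$, plus a term supported at $u=1/Q$. Since $\Delta$ is antisymmetric in $w_1$ and $w$, it follows that
\[
\Delta=\mathrm{const}\cdot\big(w_1^{-1}\delta(u/Q)-w^{-1}\delta(Qu)\big).
\]
This is \eqref{DVA} up to a constant. The constant is fixed by the vacuum expectation value of $E_{-1}E_0$. As $E_{-1}=-Q^{-2}D^*_{-1}$, this value is $Q^{-2}\bar M=Q^{-2}(1-p)(1-p^{*-1})$. \qed

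\section{Conclusion\label{sect:conclu}}

Up to a Heisenberg factor, the level one module of the Baxter--Belavin algebra is the space of symmetric functions, with Macdonald parameters $(p^{-1},p^*)$. The integer $N$ enters only as a slope in the elliptic Hall algebra. To lowest order, the two types of vertex operators remove a row and a column of a partition.

Several questions remain. Formula \eqref{X} makes sense whenever $s$ is not a root of unity, but we have proved the exchange relations only for algebraically independent $p$ and $q$. We have not compared $\cH$ term by term with the formal modules of \cite{JKOS}. The fusion theorem is proved only for $N=2$; for larger $N$ we expect $\bar E(w)$ to generate a twisted deformed $W_N$ algebra and to be a fusion of $N$ vertex operators. Finally, correlation functions of the lattice model are traces over $\cH$ of products of the operators \eqref{X}, and we have not evaluated these traces.

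\appendix
\section{The elliptic $R$-matrix\label{app}}

We use the theta functions
\[
\vartheta\big[{\textstyle{\gamma_1\atop\gamma_2}}\big](u)=\sum_{m\in\ZZ}e^{i\pi(m+\gamma_1)^2\tau+2i\pi(m+\gamma_1)(u+\gamma_2)}.
\]
For $\alpha\in\ZZ^2$, let $\vartheta_\alpha$ have characteristics $\gamma_i=\frac12+\frac{\alpha_i}N$, and let $I_\alpha=g^{\alpha_2}h^{\alpha_1}$. With $z=e^{2i\pi u/N}$, Belavin's matrix \cite{Bel} is
\[
B(z|\tau,\eta)=\frac{\vartheta_0(\eta)}{\vartheta_0(u+\eta)}\sum_{\alpha\in\ZZ_N^2}\frac{\vartheta_\alpha(u+\eta/N)}{N\,\vartheta_\alpha(\eta/N)}\;I_\alpha\otimes I_\alpha^{-1}.
\]
It commutes with $g\otimes g$ and $h\otimes h$. Its poles are simple and lie at $z^N\in e^{-2i\pi\eta}e^{2i\pi\tau\ZZ}$. With $P$ the permutation matrix, it satisfies \cite{RT}, \cite[App.~B]{AFR}
\begin{equation}\label{B1}
B(1)=P,\qquad B_{12}(z)B_{21}(z^{-1})=1.
\end{equation}
We have $g^{-1}I_\alpha g=\omega^{\alpha_1}I_\alpha$ and $hI_\alpha h^{-1}=\omega^{\alpha_2}I_\alpha$. The quasi-periodicity of theta functions then gives
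\begin{equation}\label{B2}
B(\omega z)=g_1^{-1}B(z)g_1,\qquad B(e^{2i\pi\tau/N}z)=e^{2i\pi\eta(N-1)/N}\,h_1^{-1}B(z)h_1.
\end{equation}
Under $\eta\to\eta-\tau$, the coefficient of index $\alpha$ in the sum becomes $z$ times that of index $\alpha-(1,0)$. The prefactor is multiplied by $z^{-N}$. Hence
\begin{equation}\label{B3}
B(z|\tau,\eta-\tau)=z^{1-N}h_2^{-1}B(z|\tau,\eta)\,h_1.
\end{equation}

\end{document}
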